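# The Durfee–Saito conjecture for isolated hypersurface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isolated hypersurface singularity in $\mathbb C^n$, $n\ge3$, satisfies $n!\,p_g<\mu$. This is Durfee's 1978 conjecture for $n=3$ and K. Saito's extension of it for general $n$. We prove the sharp form proposed by Yau and determine when equality holds. We also prove the strong spectral genus conjecture of Eriksson and Freixas i Montplet.

## 1. Introduction

Chen and Ishii [CI] showed that $-K^2$ bounds the geometric genus and the multiplicity of a normal surface singularity, and that the converse fails. One would like to know the sharp inequalities among such invariants. For a hypersurface singularity in $\mathbb C^3$ and a resolution with exceptional curve $E$, Laufer's formula [La] reads
$$1+\mu=12p_g+K^2+\chi(E).\tag{1.1}$$
The central problem is then Durfee's conjecture $6p_g\le\mu$ [Du]. K. Saito [Sa] extended it to $n!\,p_g<\mu$ for isolated hypersurface singularities in $\mathbb C^n$.

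**Previous results.** For $n=3$ the conjecture was known for:

- multiplicity two (Tomari [To]) and three (Ashikaga);
- weighted homogeneous germs (Xu–Yau [XY]);
- suspensions (Némethi) and absolutely isolated singularities (Melle-Hernández);
- germs whose link is an integral homology sphere (Kollár–Némethi [KoN], where the earlier cases are surveyed);
- germs with $\chi(E)\ge0$ on the minimal resolution (Enokizono [En]).

For $n\ge4$ it was known for weighted homogeneous germs (Yau–Zhang [YZ]) and for Newton nondegenerate germs with large Newton diagram (Kerner–Némethi [KeN]). It is stated as open in [EF2].

**Theorem A.** *Let $X=\{f=0\}\subset(\mathbb C^n,0)$, $n\ge3$, be an isolated singularity with Milnor number $\mu$, geometric genus $p_g$ and multiplicity $\nu\ge2$. Then*
$$n!\left(p_g-\binom\nu n\right)\le\mu-(\nu-1)^n.\tag{1.2}$$
*Equality holds if and only if the projectivized tangent cone of $X$ is smooth. In particular, $n!\,p_g<\mu$.*

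The last assertion follows because $n!\binom\nu n<(\nu-1)^n$. Yau conjectured (1.2) for weighted homogeneous germs. Even for these it was known in full only in small dimensions, starting with [XY]. For surfaces, (1.2) says
$$6p_g\le\mu-\nu+1,\qquad\text{equivalently}\qquad -K^2+\nu\le 6p_g+\chi(E).$$

For an isolated singularity $g$ in $m$ variables with spectral numbers $\alpha\in(0,m)$, the *spectral genus* is $\tilde p_g=\sum_{\alpha<1}(1-\alpha)$.

**Theorem B.** *For $m\ge2$ we have $(m+1)!\,\tilde p_g\le\mu-1$.*

This is the strong conjecture of [EF1]. It was proved there for homogeneous germs, irreducible or quasi-homogeneous curves, and nondegenerate germs with large Newton diagram.

**Method.** Surfaces are treated with (1.1) and polar curves. For $n\ge4$ we reduce modulo a large prime $p$. Up to a fixed factor, $f^{p-1}$ lies in the Frobenius power $I^{[p]}$ of the adjoint ideal, which has colength $p^np_g$. Frobenius powers are stable under differentiation. Differentiating $f^{p-1}$ therefore bounds this colength by the colengths of the powers of the Jacobian ideal on $X$.

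This gives $n!\,p_g\le\mu+\mu'$, where $\mu'$ is the Milnor number of a general hyperplane section. We remove $\mu'$ by running the argument on the blow-up of the origin and counting standard monomials.

The compatibility of $\pi_*\omega_Y$ with the Cartier operator is familiar from the theory of $F$-singularities (Fedder, Smith, Hara, Mehta–Srinivas). Comparing multiplicities through initial ideals is in the spirit of de Fernex–Ein–Mustață.

## 2. Preliminaries

By finite determinacy and Bertini's theorem, we may assume that $f$ is an irreducible polynomial and that $X\subset\mathbb A^n$ is smooth away from $0$. For any resolution $Y\to X$ we have $p_g=\dim\Gamma(\omega_X)/\Gamma(\omega_Y)$. Let $\mathfrak m$ be the ideal of $0$ and $J$ the Jacobian ideal. Let $C=\{f_\nu=0\}\subset\mathbb P^{n-1}$ be the projectivized tangent cone. We write $x_+=\max(x,0)$.

Let $\mu^{(i)}$ be the Milnor number of the restriction of $f$ to a general $i$-plane, and put
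$$a=\nu-1,\qquad \varepsilon_i=\mu^{(i)}-a^i.$$
The partial derivatives of the restriction have order at least $a$. Hence $\varepsilon_i\ge0$, with equality exactly when their degree $a$ parts have no common nonzero root. In particular, $\varepsilon_{n-1}=0$ if and only if $\operatorname{Sing}C$ is finite.

We use Teissier's formulas [Te] for mixed multiplicities in $A=\mathcal O_{X,0}$:
$$e(J;A)=\mu^{(n)}+\mu^{(n-1)},\qquad e(J^{[n-2]},\mathfrak m;A)=\mu^{(n-1)}+\mu^{(n-2)}.\tag{2.1}$$

Let $S=\mathbb C[t,y_1,\dots,y_n]$, with $\deg y_i=1$ and $\deg t=-1$, and set $x_i=ty_i$. Then $S_j=t^{-j}\mathfrak m^j$, where $\mathfrak m^j=(1)$ for $j\le0$. Put
$$F=t^{-\nu}f(ty)\in S_\nu,\qquad \bar S=S/(F),\qquad\mathfrak j=(F_{y_1},\dots,F_{y_n}).$$
For $k,l\ge0$ let
$$H(k,l)=\dim(\bar S/\mathfrak j^k)_{ak+l}=\operatorname{length}(\mathfrak m^{ak+l}A/\mathfrak m^lJ^kA).$$
For $k,l\gg0$ this is a polynomial of degree at most $n-1$. Let $\Theta$ be its homogeneous part of degree $n-1$. By (2.1),
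$$\Theta(k,0)=\frac{\varepsilon_n+\varepsilon_{n-1}}{(n-1)!}k^{n-1},\qquad \partial_l\Theta(k,0)=\frac{\varepsilon_{n-1}+\varepsilon_{n-2}}{(n-2)!}k^{n-2}.\tag{2.2}$$

"Off $y=0$" means after inverting any one of the $y_i$. Saturation is always with respect to $(y)=(y_1,\dots,y_n)$.

The blow-up $B$ of $0\in\mathbb A^n$ has charts $\operatorname{Spec}T_i$, where $T_i=(S_{y_i})_0$ and $S_{y_i}=T_i[y_i^{\pm1}]$. Ideal sheaves on $B$ correspond to saturated homogeneous ideals of $S$. Write $\mathcal O_B(1)=\mathfrak m\mathcal O_B$. The strict transform $V$ of $X$ is defined by $F$, and adjunction gives
$$\omega_V=\mathcal O_V(j_0),\qquad j_0=\nu-n+1.$$
Since $n\ge3$, we have $H^1(B,\mathcal O(j))=0$ for all $j$. Therefore
$$\Gamma(\omega_V)\cong\bar S_{j_0},\qquad \dim\Gamma(\omega_X)/\Gamma(\omega_V)=\operatorname{length}(A/\mathfrak m^{j_0})=\binom\nu n.\tag{2.3}$$

## 3. Surfaces

**Proposition 3.1.** *Let $n=3$. Then $6p_g<\mu$. If $\varepsilon_2>0$, then $6p_g<\mu-a$.*

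*Proof.* Let $Y$ be the minimal resolution of the normalization of $V$, and let $E=\sum E_i$ be the reduced fibre over $0$. Write $\mathfrak m\mathcal O_Y=\mathcal O(-Z)$ with $Z=\sum m_iE_i$. Put
$$d_i=-Z\cdot E_i\ge0,\qquad r=\sum d_i,\qquad E^+=\sum_{d_i>0}E_i.$$
Then $\sum m_id_i=\nu$, so $1\le r\le\nu$. By minimality, every $(-1)$-curve lies in $E^+$. Each component $E_i$ of $E^+$ maps onto an irreducible plane curve $C_i\subset C$. Let $c_*$ be the largest degree of these curves.

Let $\omega=\operatorname{Res}(dx_1dx_2dx_3/f)$, and let $K$ be its divisor on $Y$. Two general linear combinations of the $f_{x_j}$ have divisors $W+\Pi$ and $W+\Pi'$ near $E$, where $W$ is the exceptional part. Thus $\Pi\cdot E_i=-W\cdot E_i$. With $\mu'=\mu^{(2)}$, formula (2.1) gives
$$\mu+\mu'=-W^2+\Pi\cdot\Pi',\qquad \mu'+a=Z\cdot\Pi.$$
Put $\hat K=K+W$. Since $K^2-W^2=\hat K\cdot K+\hat K\cdot\Pi$, formula (1.1) becomes
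$$2(\mu-6p_g)=\bigl(\hat K\cdot K+\chi(E)\bigr)+\bigl(\hat K\cdot\Pi+\Pi\cdot\Pi'\bigr)-\mu'-1.\tag{3.1}$$

Up to sign, the forms $f_{x_j}\omega$ are the forms $dx_k\wedge dx_l$. At a general point of $E_i=\{s=0\}$, write $x_k=s^{m_i}\xi_k(w)+\cdots$. Then
$$dx_k\wedge dx_l=\bigl(m_is^{2m_i-1}(\xi_k\xi_l'-\xi_l\xi_k')+O(s^{2m_i})\bigr)\,ds\wedge dw.\tag{3.2}$$
So the coefficient of $E_i$ in $\hat K$ is $2m_i-1$ if $d_i>0$, and is at least $2m_i$ otherwise.

Let $\mu_E$ be the sum of the Milnor numbers of the singular points of the curve $E$. Then $\chi(E)=-E\cdot(K+E)+\mu_E$. Only $(-1)$-curves meet $K$ negatively, so
$$\hat K\cdot K+\chi(E)=(\hat K-E)\cdot K-E^2+\mu_E\ge-2(\nu-r)+1+\mu_E.\tag{3.3}$$

Now restrict the linear system of the curves $\Pi$ to the normalization of $E^+$. By (3.2), its moving part on $E_i$ is pulled back from the Gauss map of $C_i$. Hence it has degree at most $d_i(\deg C_i-1)$.

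Let $\mathfrak q$ be the base ideal at $x\in E^+$, and let $\tilde{\mathcal O}$ be the normalization of $\mathcal O_{E^+,x}$. The fixed part over $x$ has degree
$$\dim\tilde{\mathcal O}/\mathfrak q\tilde{\mathcal O}\le\delta(E^+,x)+\dim\mathcal O_{Y,x}/\mathfrak q\le\mu(E,x)+(\Pi\cdot\Pi')_x.$$
Thus $E^+\cdot\Pi\le r(c_*-1)+\mu_E+\Pi\cdot\Pi'$. As $\hat K\ge2Z-E^+$, we get
$$\hat K\cdot\Pi+\Pi\cdot\Pi'\ge2(\mu'+a)-r(c_*-1)-\mu_E.$$
Together with (3.1) and (3.3), this gives
$$2(\mu-6p_g)\ge\mu'-2+r(3-c_*).\tag{3.4}$$

If $\varepsilon_2=0$, then $C$ is reduced, so $r=\nu$. Since $c_*\le\nu$ and $\mu'=a^2$, the right side of (3.4) is at least $\nu-1>0$.

If $\varepsilon_2>0$ and $\nu\ge3$, then $C$ is not reduced, so $c_*\le\nu-2$. Also $\mu'\ge a^2+1$. Hence
$$2(\mu-6p_g-a)\ge\nu^2-4\nu+2+r(5-\nu).$$
The right side is linear in $r$. It equals $\nu^2-5\nu+7>0$ at $r=1$ and $\nu+2>0$ at $r=\nu$.

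If $\varepsilon_2>0$ and $\nu=2$, then $\mu\ge2$. Tomari's inequality $8p_g<\mu$ for double points [To] gives $6p_g<\mu-1$. ∎

## 4. Higher dimensions: preparation over $\mathbb C$

In Sections 4–6 we assume $n\ge4$.

Let $\pi:Y\to V$ be a resolution that is an isomorphism over $X\setminus0$. Write $\mathfrak m\mathcal O_Y=\mathcal O(-Z)$, and choose $Y$ so that $Z$ has simple normal crossing support. For $0\le\theta<1$ put
$$p_g(\theta)=\dim\Gamma(\omega_X)/\Gamma\bigl(\omega_Y(-\lfloor\theta Z\rfloor)\bigr),\qquad\bar p_g=\int_0^1p_g(\theta)\,d\theta\ge p_g.$$
We prove the following stronger statement, which will also give Theorem B.

**Proposition 4.1.** *Put $q=\bar p_g-\binom\nu n$. Then $n!\,q\le\varepsilon_n$. The inequality is strict if $\varepsilon_{n-1}>0$.*

Fix a common multiple $N$ of the coefficients of $Z$. From now on $\theta$ runs through $0,1/N,\dots,(N-1)/N$. Let $I_\theta\subset S$ be the saturated homogeneous ideal containing $F$ whose sheaf $\mathcal I_\theta$ satisfies
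$$\pi_*\omega_Y(-\lfloor\theta Z\rfloor)=\mathcal I_\theta\,\omega_V.\tag{4.1}$$
It contains a power of $t$. By (2.3),
$$q=\frac1N\sum_\theta\dim(S/I_\theta)_{j_0}.\tag{4.2}$$

We need to control cancellation of poles among the derivatives of $1/F$. For this we use two known theorems. Let $U$ be a smooth affine variety and $\Sigma\subset U$ a smooth divisor. Let $\mathcal D$ be the ring generated by functions and vector fields tangent to $\Sigma$, and let $\mathcal M$ be a finitely generated $\mathcal D$-module.

**(G)** (Ginsburg [Gi, Appendix]; see also [WZ].) Suppose $\mathcal M$ has no nonzero sections supported on $\Sigma$ and is regular holonomic on $U\setminus\Sigma$. Then its characteristic variety in the logarithmic cotangent bundle is the closure of its part over $U\setminus\Sigma$.

**(B)** (Björk [Bj, A.IV.4.10–4.11]; see [BVWZ, Proposition 4.4.1].) Suppose $\mathcal M$ is pure, that is, all its nonzero submodules have characteristic varieties of the same dimension. Then $\mathcal M$ has a good filtration whose associated graded module has no embedded primes.

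Let $D=S\langle\partial_{y_1},\dots,\partial_{y_n}\rangle$, with order filtration $D_k$. Inside $S[1/F]/S$ put
$$\delta=[1/F],\qquad M=D\delta,\qquad P_k=F^{-k-1}S/S.$$

**Lemma 4.2.** *There is a constant $c_0\ge0$ such that, off $y=0$, we have $M\cap P_k\subset D_{k+c_0}\delta$ for all $k$.*

*Proof.* Work on $U=\operatorname{Spec}S_{y_i}$, with $\Sigma=\{t=0\}$. On elements of degree $j$, the operator $t\partial_t$ equals $\sum y_l\partial_{y_l}-j$. So $M$ is a $\mathcal D$-module with good filtration $D_k\delta$. It has no $t$-torsion, because $t$ and $F$ are coprime.

On $t\ne0$ we have $(F,\mathfrak j)=(1)$. There $D_k\delta=P_k$, and $M$ is the regular holonomic local cohomology module of the smooth hypersurface $F=0$. By (G), every nonzero submodule of $M$ has a characteristic variety of dimension $n+1$, with no component inside $t=0$.

By (B), there is a good filtration $G_\bullet$ such that $t$ is a nonzerodivisor on $\operatorname{gr}^GM$. Then $t$ is a nonzerodivisor on every $M/G_k$. Any two good filtrations agree up to bounded shifts. So $P_k\subset G_{k+c_1}$ on $t\ne0$ for some $c_1$, and hence
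$$M\cap P_k\subset G_{k+c_1}\subset D_{k+c_0}\delta$$
on $U$ for some $c_0$. ∎

Put $M_k=D_{k+c_0}\delta\cap P_k$. The Rees ring of $D$ is noetherian, so this is a good filtration. Thus there are finitely many homogeneous elements $m_i\in M_{k_i}$, including $\delta\in M_0$, such that
$$M_k=\sum_iD_{k-k_i}m_i.\tag{4.3}$$
Define
$$\phi:\operatorname{gr}M\to\bar S[\zeta],\qquad[g/F^{k+1}]\mapsto(-1)^kg\,\zeta^k/k!.$$
This map is linear over $\operatorname{gr}D$, where the symbol of $\partial_{y_i}$ acts on the target by $F_{y_i}\zeta$. By Lemma 4.2, it is injective off $y=0$. Write its image as $\bigoplus\mathfrak a_k\zeta^k$. For a large constant $c$ we have
$$D_k\delta\subset M_k\subset D_{k+c}\delta,\qquad\mathfrak j^k\bar S\subset\mathfrak a_k\subset\mathfrak j^{k-c}\bar S.\tag{4.4}$$

Choose the linear coordinate $y_n$ very generally, and put $S'=S/(y_n)$ and $\bar S'=\bar S/(y_n)$. After enlarging $c$, the following hold.

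**(a)** We have $t^c\in I_0$, and $y_n$ does not divide $f_\nu$.

**(b)** The element $y_n$ is a nonzerodivisor on each $S/I_\theta$. Off $y=0$, it is a nonzerodivisor on each $\bar S/\mathfrak a_k$.

**(c)** The module $\bar S'/\mathfrak j^k$ has no $(y)$-torsion in degrees $\ge ak+c$.

Only (c) needs an argument. Consider the finitely generated algebra $\operatorname{gr}_{\mathfrak j}\bar S'$, and give the degree $j$ part of its $k$-th summand the weight $j-ak$. The generators $y_i,t,F_{y_i}$ have weights $1,-1,0$. The annihilator of a general linear form $\ell(y)$ is finitely generated and killed by a power of $(y)$, so its weights are bounded above. Hence $\ell$ is injective on $\bar S'/\mathfrak j^k$ in degrees $\ge ak+c$.

## 5. Reduction modulo $p$

**Lemma 5.1.** *For every large prime $p$, these data have a reduction to $\Bbbk=\overline{\mathbb F}_p$ with the following properties.*

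1. *The varieties $X\setminus0$ and $Y$ are smooth, $V$ is integral, and $\pi$ is birational.*
2. *The function $H$ and the number $\dim\operatorname{Sing}C$ are unchanged.*
3. *With $M_k$ defined by (4.3), statements (4.1), (4.2), (4.4) and (a)–(c) hold, with the same $q$ and $c$.*
4. *For $k<p$, the map $M_k/M_{k-1}\to P_k/P_{k-1}\cong\bar S$ has image $\mathfrak a_k$ and is injective off $y=0$.*

*Proof.* Define everything over a finitely generated subring $\Lambda\subset\mathbb C$, using (4.3) to define the $M_k$. We invert an element of $\Lambda$ so that the finitely many $\phi(m_i)$ are defined over $\Lambda$. Then so is $\phi$. Assertion 1, base change in (4.1), and the constancy of $\dim\operatorname{Sing}C$ are standard.

For the assertions involving all $k$, we use generic freeness in the form of [HR, Lemma 8.1]. It says that if $R\to R'$ is a map of finitely generated $\Lambda$-algebras, then the quotient of a finite $R'$-module by a finite $R$-submodule becomes $\Lambda$-free after inverting one nonzero element of $\Lambda$. Apply it to the following finite list:

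- $\bar S$, $\bar S'$, $S/I_\theta$ and $S/(I_\theta,y_n)$;
- $\operatorname{gr}_{\mathfrak j}\bar S$, $\operatorname{gr}_{\mathfrak j}\bar S'$ and $(\operatorname{gr}_{\mathfrak j}\bar S')/(\ell)$;
- $\operatorname{gr}M$, $\operatorname{coker}\phi$ and $(\operatorname{coker}\phi)/(y_n)$.

The Hilbert functions, and the kernels of $\phi$, $y_n$ and $\ell$, then commute with every specialization $\Lambda\to\Bbbk$. This gives assertions 2 and 3.

Finally, the reduction of $\operatorname{gr}_kM$ surjects onto the module $M_k/M_{k-1}$ formed over $\Bbbk$. Its composite with the map to $\bar S$ is $(-1)^kk!\,\phi$. For $k<p$ the scalar is a unit, which gives assertion 4. ∎

We now work over $\Bbbk$. Let $\mathfrak b\subset S$ be the saturation of
$$\{g\in S:[g/F^p]\in M_{p-1}\},$$
and let $\mathfrak b'\subset S'$ be the saturation of $\mathfrak bS'$. Since $\partial_y^\alpha(1/F)=\partial_y^\alpha(F^{p-1})/F^p$, formula (4.4) gives
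$$\bigl(F^p,\ \partial_y^\alpha F^{p-1}:|\alpha|\le p-1\bigr)\subset\mathfrak b\subset\bigl(F^p,\ \partial_y^\alpha F^{p-1}:|\alpha|\le p-1+c\bigr)^{\rm sat}.\tag{5.1}$$

Off $y=0$, Lemma 5.1 gives $M_{p-1}\cap P_k=M_k$ for $k<p$. So there the $F$-adic filtration of $S/\mathfrak b$ has graded pieces
$$F^{p-1-k}\cdot\bar S/\mathfrak a_k,\qquad0\le k<p.\tag{5.2}$$
It follows that $\mathfrak b$ contains a power of $t$. By (b), it also follows that $y_n$ is a nonzerodivisor on $S/\mathfrak b$, and that off $y=0$ the graded pieces of $S'/\mathfrak b'$ are the reductions of (5.2) modulo $y_n$.

**Lemma 5.2.** *We have $t^{c+\lceil\theta p\rceil}\mathfrak b\subset I_\theta^{[p]}$.*

*Proof.* Put $h=c+\lceil\theta p\rceil$. Take a chart $T=\Bbbk[u_1,\dots,u_n]$ of $B$, with exceptional divisor $u_1=0$ and with $V=\{\tilde f=0\}$. Let $\Phi:T\to T$ be the Cartier operator in these coordinates. The Cartier operator on rational top forms of $V$ is
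$$\operatorname{Res}\frac{g\,du}{\tilde f}\longmapsto\operatorname{Res}\frac{\Phi(g\tilde f^{p-1})\,du}{\tilde f}.$$
It preserves regular forms on $Y$. Since $\lceil\theta p\rceil Z\ge p\lfloor\theta Z\rfloor$, it maps $\omega_Y(-\lceil\theta p\rceil Z)$ into $\omega_Y(-\lfloor\theta Z\rfloor)$. By (a), this gives $\Phi(u_1^h\tilde f^{p-1}T)\subset\mathcal I_\theta$.

Write $u_1^h\tilde f^{p-1}=\sum g_\alpha^pu^\alpha$ with $0\le\alpha_i<p$. Each $g_\alpha$ lies in $\Phi(u_1^h\tilde f^{p-1}T)$. Hence $t^hF^{p-1}\in I_\theta^{[p]}$ off $y=0$.

The ideal $I_\theta^{[p]}$ is saturated, by flatness of Frobenius. It is also stable under every $\partial_{y_i}$ and contains $F^p$. Now apply (5.1). ∎

**Lemma 5.3.** *We have*
$$\limsup_{p\to\infty}p^{-n}\dim(S/\mathfrak b)_{\nu p}\le\int_0^1\Theta(s,s)\,ds.$$

*Proof.* For $|\alpha|=k<p$,
$$\partial_y^\alpha F^{p-1}\equiv(-1)^kk!\,F^{p-1-k}\prod_iF_{y_i}^{\alpha_i}\pmod{F^{p-k}}.$$
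By (5.1), the $F$-adic graded piece of $S/\mathfrak b$ generated by $F^{p-1-k}$ is therefore a quotient of $\bar S/\mathfrak j^k$. This gives $\dim(S/\mathfrak b)_{\nu p}\le\sum_{k<p}H(k,k+\nu)$, and the lemma follows. ∎

For $s>0$ define
$$\vartheta(s,u)=\begin{cases}\partial_l\Theta(s,u),&u>0,\\[4pt]\dfrac{\varepsilon_{n-1}+\varepsilon_{n-2}}{(n-2)!}\,s\,(s+u/a)_+^{n-3},&u\le0.\end{cases}$$

**Lemma 5.4.** *If $p\to\infty$ and $j/p\to\nu-w$, then*
$$\liminf p^{1-n}\dim(S'/\mathfrak b')_j\ge\int_0^1\vartheta(s,s-w)\,ds.$$

*Proof.* Let $W_k$ be $\bar S'/\mathfrak j^k$ modulo its $(y)$-torsion. By (4.4) and the reduction of (5.2) modulo $y_n$,
$$\dim(S'/\mathfrak b')_j\ge\sum_{c\le k<p}\dim(W_{k-c})_{j-\nu(p-1-k)}.$$
By Fatou's lemma, it suffices to show that
$$\liminf p^{2-n}\dim(W_k)_{ak+l}\ge\vartheta(s,u)\quad\text{when } k/p\to s>0,\ l/p\to u.\tag{5.3}$$
For $u>0$, property (c) gives $\dim(W_k)_{ak+l}\ge H(k,l)-H(k,l-1)$, which proves (5.3). For $u\le-as$ there is nothing to prove.

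For the remaining range, note that $W_k$ is killed by a power of $t$. Its $t$-adic graded pieces are cyclic modules over $\Bbbk[y]/(y_n,f_\nu)$, generated in degrees $\le0$. This ring is generated in degrees $\le a$ as a module over a polynomial ring in $n-2$ linear forms. So $W_k$ has a finite filtration whose quotients are cyclic modules over that polynomial ring, each generated in some degree $d\le a$.

By Macaulay's theorem, the Hilbert function of such a cyclic module, divided by $\binom{i-d+n-3}{n-3}$, is nonincreasing in $i\ge d$. Therefore
$$\dim(W_k)_i\ge\Bigl(\frac{i-a}{i'-a}\Bigr)^{n-3}\dim(W_k)_{i'}\qquad(a<i\le i').$$
Take $i=ak+l$ and $i'=ak+\lceil\eta p\rceil$ with $\eta>0$, and apply the case already proved. Letting $\eta\to0$ and using (2.2) gives (5.3). ∎

## 6. Counting monomials

### 6.1. The basic inequality

The *initial monomial* of a polynomial will be the one whose exponent vector is lexicographically smallest, read in the order $y_n,y_{n-1},\dots,y_1,t$. A monomial is *standard* for a homogeneous ideal if it is not the initial monomial of any element of the ideal.

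Our ideals contain a power of $t$, so their quotients have finite-dimensional graded pieces. The standard monomials form a basis of these pieces. We use two further facts.

- The variable $y_n$ is a nonzerodivisor modulo $\mathfrak b$ and modulo $I_\theta$. So for these ideals, being standard does not depend on the exponent of $y_n$. We choose $y_{n-1}$ generally over $\Bbbk$, so that the same holds for $\mathfrak b'$ and $y_{n-1}$.
- We have $\operatorname{in}(I_\theta^{[p]})=\operatorname{in}(I_\theta)^{[p]}$. Indeed, one inclusion is clear, and the Hilbert functions agree because $S$ is free over $S^p$.

Let $\Omega$ be the set of $(\gamma,b)\in\mathbb R_{\ge0}^{n-1}\times\mathbb R_{\ge0}$ such that $y^{\lfloor p\gamma\rfloor}t^{\lfloor pb\rfloor}$ is standard for $\mathfrak b$. Define $\Omega'\subset\mathbb R_{\ge0}^{n-2}\times\mathbb R_{\ge0}$ in the same way from $\mathfrak b'$. Both are *down-sets*: they are stable under decreasing coordinates. On both, the coordinate $b$ is bounded. Restricting polynomials to $y_n=0$ shows that
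$$(\beta,b)\in\Omega'\ \Longrightarrow\ (\beta,z,b)\in\Omega\ \text{ for all }z\ge0.\tag{6.1}$$

Call $|\gamma|-b$ the *degree* of a point and $|\lfloor\gamma\rfloor|-\lfloor b\rfloor$ its *level*, where $|\cdot|$ is the sum of the coordinates. Counting cubes of side $1/p$ gives
$$\begin{aligned}\operatorname{vol}(\Omega\cap\{\deg\le\nu\})&\le p^{-n}\dim(S/\mathfrak b)_{\nu p},\\ \operatorname{vol}(\Omega'\cap\{\deg\le\tau\})&\ge p^{1-n}\dim(S'/\mathfrak b')_{\lfloor\tau p\rfloor-n}.\end{aligned}\tag{6.2}$$

Suppose $(\gamma,b)\in\mathbb N^{n-1}\times\mathbb N$ has degree at most $j_0$ and $y^\gamma t^b$ is standard for $I_\theta$. There are exactly $\dim(S/I_\theta)_{j_0}$ such points. The monomial $(y^\gamma t^b)^p(y_1\cdots y_{n-1}t)^{p-1}$ is standard for $I_\theta^{[p]}$. By Lemma 5.2, its quotient by $t^{c+\lceil\theta p\rceil}$ is standard for $\mathfrak b$. So, up to volume $O(1/p)$, the set $\Omega$ contains the box
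$$(\gamma+[0,1)^{n-1})\times[\,b+1-\theta-\tfrac1N,\ b+1-\theta).$$
These boxes are disjoint and have volume $1/N$. Hence (4.2) gives
$$\operatorname{vol}(\Omega\cap\{\text{level}\le j_0\})\ge q-O(1/p).\tag{6.3}$$
Every point of level at most $j_0$ has degree less than $j_0+n-1=\nu$.

We next find further points of $\Omega$ of degree at most $\nu$. For a point $(\beta,b)\in\Omega'$ of level $L$, put
$$d=\nu-|\beta|+b,\qquad\rho=\sum_{i=1}^{n-2}(1-\{\beta_i\})+\{b\},$$
where braces denote fractional parts. Then $d-\rho=j_0+1-L$. The point $(\beta,z,b)$ has degree $\le\nu$ and level $>j_0$ exactly when $d-\rho\le z\le d$. Combining this with (6.1)–(6.3), we obtain
$$q\le p^{-n}\dim(S/\mathfrak b)_{\nu p}-\int_{\Omega'}\min(d,\rho)_++O(1/p).\tag{6.4}$$

### 6.2. Replacing $\rho$ by a constant

Put
$$\sigma=\begin{cases}0,&\varepsilon_{n-1}=0,\\ 1/2,&\varepsilon_{n-1}>0,\ n\ge5,\\ 1/3,&\varepsilon_{n-1}>0,\ n=4,\ a=1,\\ 1/(6a),&\varepsilon_{n-1}>0,\ n=4,\ a\ge2.\end{cases}$$

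**Lemma 6.1.** *For $p\gg0$,*
$$\int_{\Omega'}\min(d,\rho)_+\ge\int_{\Omega'}\min(d,1+\sigma)_+.$$

*Proof.* Where $L>j_0$ we have $d\le\rho$, and the inequality holds pointwise. Where $L\le j_0+1$, the left integrand is $\rho$.

On a down-set of a unit lattice cube, the average of each $1-\{\beta_i\}$ is at least $1/2$. So the average of $\rho$ is at least $(n-2)/2$. This proves the lemma when $\sigma=0$ or $n\ge5$.

Now let $n=4$ and $\varepsilon_3>0$. Write the fibre of $\Omega'$ over $\beta$ as $[0,\lambda(\beta))$, and put $h(\beta)=|\lfloor\beta\rfloor|-j_0$. Let $\Omega''\subset\Omega'$ consist of the points satisfying either

- $h\le0$, or
- $h\ge1$, $\lambda>h$ and $b\ge h-1$.

Outside $\Omega''$ we have $L>j_0$, and on $\Omega''$ we have $L\le j_0+1$. Moreover, $\Omega''$ meets each unit lattice cube in a down-set of that cube. So the difference $\Delta$ of the two integrals satisfies
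$$\Delta\ge\int_{\Omega''}(\rho-1-\sigma)\ge\int_{\Omega''}(\{b\}-\sigma).$$
Consider
$$\psi(x)=\int_0^x(\{b\}-\sigma)\,db=\lfloor x\rfloor(\tfrac12-\sigma)+\tfrac12(\{x\}-\sigma)^2-\tfrac12\sigma^2.$$
Since $\sigma\le1/3$, we have $\psi(x)\ge0$ for $x\ge1$. So the fibres with $h\ge1$ contribute nonnegatively. For all $x\ge0$ we have
$$\psi(x)\ge\tfrac12\bigl(\min(x,\tfrac12)-\sigma\bigr)_+^2-\tfrac12\sigma^2.$$
The region $h\le0$ has area $\binom a2$. Therefore
$$\Delta\ge\frac12\int_{h\le0}\bigl(\min(\lambda,\tfrac12)-\sigma\bigr)_+^2\,d\beta-\frac{\sigma^2}2\binom a2.\tag{6.5}$$
This settles the case $a=1$.

Let $a\ge2$, so that $h\le0$ on $[0,1)^2$. Since $\varepsilon_3>0$, the set $\operatorname{Sing}C$ has positive dimension and meets $y_4=0$. We may take $y_1,y_2$ to vanish at such a point. Give $y_1,y_2,y_3,y_4,t$ the weights $1,1,0,1,2$. Then every monomial of $F$ has weight at least $2$.

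The monomials of weight at least $p-1-c$ span a saturated ideal, both in $S$ and in $S'$. By (5.1), these ideals contain $\mathfrak b$ and $\mathfrak b'$ respectively. Hence
$$\lambda(\beta)\ge\tfrac12(1-\beta_1-\beta_2)-O(1/p).$$
Substituting in (6.5) gives
$$\Delta\ge\frac1{96}\Bigl(1-\frac1{3a}\Bigr)^4-\frac1{144}\Bigl(1-\frac1a\Bigr)-O(1/p).$$
This is positive for large $p$, because $(1-\frac1{3a})^4>1-\frac4{3a}\ge\frac23(1-\frac1a)$. ∎

### 6.3. Proof of Proposition 4.1

We have
$$\int_{\Omega'}\min(d,1+\sigma)_+=\int_0^{1+\sigma}\operatorname{vol}(\Omega'\cap\{\deg\le\nu-w\})\,dw.$$
Let $p\to\infty$ in (6.4). Lemmas 5.3, 5.4 and 6.1, together with (6.2) and Fatou's lemma, give
$$q\le\int_0^1\Bigl(\Theta(s,s)-\int_{s-1-\sigma}^{s}\vartheta(s,u)\,du\Bigr)ds.$$
Now $\int_0^s\vartheta(s,u)\,du=\Theta(s,s)-\Theta(s,0)$. Using (2.2), we obtain
$$n!\,q\le\varepsilon_n+\varepsilon_{n-1}-G\,(\varepsilon_{n-1}+\varepsilon_{n-2}),\tag{6.6}$$
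where
$$G=n(n-1)\int_0^1\!\!\int_0^{1+\sigma-s}s\,(s-u/a)_+^{n-3}\,du\,ds\ge0.$$
If $\varepsilon_{n-1}=0$, we are done. Otherwise it suffices to show that $G>1$.

Let $n\ge5$. Then $G$ is nondecreasing in $a$. Taking $a=1$ gives
$$G\ge\frac{n(n-1)}{n-2}\int_0^1s\Bigl(s^{n-2}-(2s-\tfrac32)_+^{n-2}\Bigr)ds\ge\frac{n-1-n2^{-n}}{n-2}>1.$$

Let $n=4$. Direct integration gives
$$G=\frac{3a}2-\frac{a^2(1-\sigma/a)^3(3a+4+\sigma)}{2(a+1)^2}.$$
For $a=1$ this equals $\frac32-\frac{22}{81}>1$. For $a\ge2$ we have
$$a^2(1-\sigma/a)^3\le a^2-\tfrac12+\tfrac1{12a^2}\le a^2-\tfrac{23}{48},$$
and
$$\bigl(a^2-\tfrac{23}{48}\bigr)\bigl(3a+4+\tfrac1{6a}\bigr)<3a^3+4a^2-a-2=(3a-2)(a+1)^2.$$
So again $G>1$. ∎

## 7. Proof of Theorem A

Propositions 3.1 and 4.1 show that $n!\,p_g<\mu$ for every isolated hypersurface singularity in $\mathbb C^n$, $n\ge3$. They also show that (1.2) holds strictly when $\varepsilon_{n-1}>0$.

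It remains to treat the case $\varepsilon_{n-1}=0$, in which $\operatorname{Sing}C$ is finite. Since $C$ is a Cartier divisor on $V$, the singularities of $V$ are isolated hypersurface singularities lying in $\operatorname{Sing}C$. By (2.3),
$$0\le p_g-\binom\nu n=\dim\Gamma(\omega_V)/\Gamma(\omega_Y)\le\sum_{x\in\operatorname{Sing}C}p_g(V,x).\tag{7.1}$$

The ideal $\mathfrak j$ defines an ideal sheaf $\mathcal J\subset\mathcal O_V$ whose zero set is $\operatorname{Sing}C$. For fixed $k$ and $l\gg0$, we have $H(k,l)=\operatorname{length}(\mathcal O_V/\mathcal J^k)$. So (2.2) gives
$$\varepsilon_n=\sum_{x\in\operatorname{Sing}C}e(\mathcal J_x).\tag{7.2}$$

If $V$ is smooth at $x\in\operatorname{Sing}C$, then $e(\mathcal J_x)>0=p_g(V,x)$. If $V$ is singular at $x$, we use that $\mathcal J_x$ is contained in the Jacobian ideal of $V$. By (2.1) and the inequality already proved,
$$e(\mathcal J_x)\ge\mu(V,x)>n!\,p_g(V,x).$$
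Thus (7.1) and (7.2) give strict inequality in (1.2) when $C$ is singular. When $C$ is smooth, they show that both sides of (1.2) vanish. ∎

## 8. Proof of Theorem B

We use three standard facts about the spectrum; see [EF1, §2]. The number of spectral numbers $\alpha\le1$ is $p_g$ (M. Saito). The spectrum is constant in $\mu$-constant families (Varchenko). The spectral numbers of $g+w^d$ are $\alpha+k/d$ with $0<k<d$.

**The case $m\ge3$.** If $\mu^{(m-1)}(g)=1$, then $g$ is of type $A_k$ and $\tilde p_g=0$. So assume $\mu^{(m-1)}(g)\ge2$. Write $\mu=\mu(g)\ge2$ and put $f=g+z^\mu$, so that $\mu(f)=\mu(\mu-1)$.

Take general linear coordinates $x_i$, and let $\Gamma$ be the curve $g_{x_2}=\dots=g_{x_m}=0$. Its intersection numbers with $g_{x_1}=0$ and with $x_1=0$ are $\mu$ and $\mu^{(m-1)}(g)$. On each branch of $\Gamma$,
$$\operatorname{ord}g_{x_1}\le(\mu-1)\operatorname{ord}x_1.$$
This is clear if $\operatorname{ord}x_1\ge2$. If $\operatorname{ord}x_1=1$, the cycle $\Gamma$ is larger than this reduced branch, so $\operatorname{ord}g_{x_1}\le\mu-1$. It follows that $g+(\eta x_1)^\mu$ has Milnor number $\mu$ for all small $\eta$.

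Let $N$ be sufficiently divisible, and let $\ell=z-\eta x_1$. The cyclic cover $w^N=\ell$ of $X=\{f=0\}$ is the hypersurface defined by
$$h_\eta=g+(w^N+\eta x_1)^\mu.$$
Its Milnor number is $N\mu(f)+(N-1)\mu(f|_{\ell=0})$, which does not depend on small $\eta$. Therefore
$$p_g(h_\eta)=p_g(g+w^{N\mu})=N\mu\,\tilde p_g(g).$$

On the other hand, for general $x_1$ and $\eta$, the form $\ell$ is general. The canonical module of the cover is $\bigoplus_{i=0}^{N-1}w^{-i}\omega_X$. A top form extends to a resolution exactly when it is locally square integrable. For $w^{-i}\xi$, this means that $\xi$ is a section of $\omega_Y(-\lfloor iZ/N\rfloor)$. Hence $p_g(h_\eta)=N\bar p_g(f)$.

Proposition 4.1, with $n=m+1$, now gives
$$(m+1)!\,\mu\,\tilde p_g(g)=(m+1)!\,\bar p_g(f)<\mu(f)=\mu(\mu-1).$$

**The case $m=2$.** Irreducible curves are covered by [EF1, Theorem A], and a node has $\tilde p_g=0$. So let $g$ have $r\ge2$ branches and not be a node.

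Take the minimal embedded resolution. Let $\nu_1,\dots,\nu_s$ be the multiplicities of the strict transforms at its centres. Let $K$ be the relative canonical divisor, $Q=\sum N_iE_i$ the exceptional part of $\operatorname{div}g$, and $E=\sum E_i$.

For $0\le\tau<1$, the number of $\alpha\le\tau$ is the colength of the multiplier ideal of $g^\tau$ [Bu]. By local vanishing and Riemann–Roch, this colength is $\frac12\lfloor\tau Q\rfloor\cdot(K-\lfloor\tau Q\rfloor)$. Its integral over $\tau$ is $\tilde p_g$. To evaluate it, use $\int_0^1\lfloor u\tau\rfloor\,d\tau=(u-1)/2$ and
$$\int_0^1\lfloor u\tau\rfloor\lfloor v\tau\rfloor\,d\tau=\frac{uv}3-\frac{u+v-1}4+\frac{\gcd(u,v)^2-u^2-v^2}{12uv}$$
for positive integers $u,v$. We also have
$$Q^2=-\sum\nu_i^2,\qquad Q\cdot K=-\sum\nu_i,\qquad Q\cdot E=-r,$$
$$E\cdot(K+E)=-2,\qquad\sum E_i^2=E^2-2(s-1),\qquad\mu=\sum\nu_i(\nu_i-1)-r+1.$$
The result is
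$$2\mu-12\tilde p_g=\sum(\nu_i-1)+r-3-E^2+\sum_{\text{nodes}}\frac{\gcd(u,v)^2}{uv}.$$
The last sum runs over the nodes of the total transform, and $u,v$ are the multiplicities of the two branches at the node.

We have $-E^2\ge1$ and $r\ge2$. Since $g$ is reducible and not a node, $\sum(\nu_i-1)\ge2$. So the right side is at least $2$, and $6\tilde p_g\le\mu-1$. ∎
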